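# A sharp Liouville theorem and propagation of smallness for harmonic functions on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$ and $s=\lfloor d/2\rfloor+1$. We prove that if a discrete harmonic function is bounded by $1$ at all but $c_dN^s$ sites of a cube of radius $N$, then it is bounded by $2$ on the concentric cube of radius $N/2$. No growth assumption is made, and the exponent is optimal in every dimension. This gives the sharp higher-dimensional form of the Liouville theorem of Buhovsky, Logunov, Malinnikova and Sodin. It also proves Wang's conjecture on the supports of harmonic functions, in a stronger quantitative form.

## 1. Introduction

Let $Q_R=\mathbb Z^d\cap[-R,R]^d$, $Q_R(x)=x+Q_R$, and
$$\Delta u(x)=\sum_{i=1}^d\big(u(x+e_i)+u(x-e_i)\big)-2d\,u(x).$$
For an integer $N\ge1$, a function $u:Q_N\to\mathbb C$ is *harmonic in $Q_N$* if $\Delta u=0$ on $Q_{N-1}$. Throughout,
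$$d\ge3,\qquad s=\lfloor d/2\rfloor+1 .$$

### Previous results

Guadie and Malinnikova [GM] and Lippner and Mangoubi [LM] proved three-circles inequalities on the lattice. These propagate smallness when $u$ has a known bound on a larger region.

Buhovsky, Logunov, Malinnikova and Sodin [BLMS] found that on $\mathbb Z^2$ smallness also propagates without such a bound. They proved that a harmonic function bounded outside $\varepsilon N^2$ sites of every large square $Q_N$ is constant. This was extended to periodic planar graphs in [BCG].

As noted in [BLMS], the statement with $\varepsilon N^d$ exceptional sites is false for $d\ge3$. The following form of their example appears in [W]. Let $\mu+\mu^{-1}$ equal $2d$ for odd $d$ and $2d-2$ for even $d$. Then
$$u(x)=\mu^{x_d}\prod_{i=1}^{d-s}(-1)^{x_{2i}}\,\mathbf 1\{x_{2i-1}+x_{2i}=0\}\tag{1.1}$$
is harmonic on $\mathbb Z^d$ and is nonzero at exactly $(2N+1)^s$ sites of $Q_N$.

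The question is therefore how many sites must carry large values. For $u(0)=1$, the best known bounds and our result are as follows.

| Source | Dimension | Sites counted | Lower bound in $Q_N$ |
|---|---|---|---|
| Li–Zhang [LZ] | $3$ | $\lvert u\rvert\ge e^{-CN^3}$ | $cN^2/\log N$ |
| Liu–Shi–Zhang [LSZ], building on [Li] | $\ge3$ | $\lvert u\rvert\ge e^{-CN^2}$ | $cN^{\lceil d/2\rceil}/\log N$ |
| Wang [W] | $3$ | $u\neq0$ | $cN^2$ |
| Wang [W] | $\ge4$ | $u\ne0$ | $cN^{d^2/(2d-1)}$ |
| This paper | $\ge3$ | $\lvert u\rvert\ge 1/2$ | $cN^{\lfloor d/2\rfloor+1}$ |

The results of [LZ, LSZ] also allow a bounded potential, which we do not treat. Wang conjectured that the optimal bound for the support is $cN^s$ for all $d\ge4$.

### New results

**Theorem 1.** *There is $c=c(d)>0$ such that, if $u$ is harmonic in $Q_N$ and $S\subset Q_N$ has at most $cN^s$ elements, then*
$$\max_{Q_{N/2}}|u|\le 2\max_{Q_N\setminus S}|u|.$$
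*The factor $2$ may also be replaced by $1+C(d)|S|^{1/d}/N$.*

**Corollary 2 (Liouville theorem).** *Let $u$ be harmonic on $\mathbb Z^d$. Suppose that for some $t\ge0$ and infinitely many $N$,*
$$\#\{x\in Q_N:|u(x)|>t\}\le cN^s .$$
*Then $u$ is constant.*

Indeed, Theorem 1 gives $|u|\le2t$ everywhere, and bounded harmonic functions are constant.

**Corollary 3 (unique continuation).** *If $u$ is harmonic in $Q_N$ and $u(0)\ne0$, then*
$$\#\{x\in Q_N:|u(x)|\ge|u(0)|/2\}>cN^s .$$
*In particular, Wang's conjecture holds.*

Otherwise Theorem 1, with $S$ the displayed set, would give $|u(0)|<|u(0)|$.

By (1.1), the order $N^s$ is optimal in all three statements. The proof uses compactness and does not give an explicit $c$.

### Method

The main task is to prove Theorem 1 with $e^{CN}$ in place of $2$. Section 3 shows that a harmonic function bounded outside $o(N^s)$ sites approximately satisfies a recurrence of order $o(N)$ along every rational $(s-1)$-plane. Such a recurrence carries bounds from the boundary of an $(s-1)$-dimensional cell to its interior.

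In Section 5 we take counterexamples at the smallest possible scale. After rescaling, their very large values concentrate on a set of finite $s$-dimensional Hausdorff measure. For odd $d$, this set misses the $(s-2)$-skeleton of a generic box, and we fill in the box face by face. For even $d$, we first rule out flat points (Section 4) and then use the Besicovitch–Federer projection theorem. Section 6 removes the exponential loss.

The commutator identity (2.2) and the algebraic setup in Step 1 of Section 3 appear in [W]. Multiplication by a polynomial vanishing on the exceptional set is used in [W] and [B]. Lemma 4.1 adapts the diagonal polynomial argument of [BLMS], and Section 6 follows the idea of their lower bound.

## 2. Elementary tools

Write $T^af(x)=f(x+a)$, $T_i=T^{e_i}$ and $\gamma_i=T_i-T_i^{-1}$. For a Laurent polynomial $g=\sum g_aT^a$, put $\|g\|=\sum|g_a|$. We use the same norm for ordinary polynomials. The *range* of $g$ is $\max\{|a|_\infty:g_a\ne0\}$.

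If $g$ is a multiple of $\Delta$ of range at most $\rho$, then $g/\Delta$ has range at most $\rho-1$. Hence $gu=0$ on $Q_{N-\rho}$ whenever $u$ is harmonic in $Q_N$.

Constants $C$ may change from line to line. They depend on $d$ and on the objects declared fixed.

**Commutators.** Let $P$ be a difference operator with constant coefficients. The coefficients may be scalars or commuting bounded operators on a normed space. Let $p$ denote multiplication by a scalar polynomial of degree at most $j$.

The map $\operatorname{ad}=[P,\cdot]$ lowers the degree of polynomial coefficients, so $\operatorname{ad}^{j+1}(p)=0$. Thus for $n\ge j$,
$$P^np=\sum_{l=0}^j\binom nl\operatorname{ad}^l(p)P^{n-l}=\sum_{i=0}^jc_i\,P^i\,p\,P^{n-i},\qquad \sum_i|c_i|\le3^n.\tag{2.1}$$
The second form follows by expanding $\operatorname{ad}^l(p)$.

For $P=\Delta$ we have $\operatorname{ad}(x_i)=\gamma_i$ and $\operatorname{ad}(\gamma_i)=0$. The Leibniz rule gives $\operatorname{ad}^j(p)=j!\,p_j(\gamma)$, where $p_j$ is the homogeneous part of $p$ of degree $j$. So, if $u$ is harmonic in $Q_N$,
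$$\Delta^j(pu)=j!\,p_j(\gamma)u\quad\text{on }Q_{N-j}.\tag{2.2}$$

**Isolating a point.** If $B\subset\mathbb Z\setminus\{0\}$ and $|B|\le k$, then $p_B(t)=\prod_{b\in B}(1-t/b)$ satisfies
$$p_B(0)=1,\qquad p_B|_B=0,\qquad |p_B(t)|\le\prod_{i=1}^k(1+|t|/i)^2\le4^{|t|+k}\quad(t\in\mathbb Z).\tag{2.3}$$

**Lemma 2.1.** *Fix nonconstant one-variable polynomials $g_1,\dots,g_n$ with $g_i(0)\ne0$. Let $k\geq 1$, and let $f$ map the lattice box $\prod_i[0,2k\deg g_i]$ to a normed space. Suppose that $\|g_i(T_i)^kf\|\le1$ wherever defined, for each $i$, and that $\|f\|>1$ at fewer than $k^n$ points. Then $\|f(0)\|\le e^{Ck}$.*

*Proof.* First let $n=1$, and let $B$ be the set of nonzero exceptional points. By (2.1) with $j=k$, and by (2.3),
$$\|g_1(T)^{2k}(p_Bf)(0)\|\le e^{Ck}.$$
Expand the expression on the left. One term is $g_1(0)^{2k}f(0)$. The others have total norm at most $e^{Ck}$, because $p_B$ vanishes on $B$. This proves the case $n=1$.

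For $n>1$, fewer than $k$ slices $\{x_n=t\}$ contain $k^{n-1}$ or more exceptional points. On the other slices, $\|f(0,\dots,0,t)\|\le e^{Ck}$ by induction. Apply the case $n=1$ to $e^{-Ck}f(0,\dots,0,\cdot)$. ∎

**Lemma 2.2.** *Fix Laurent polynomials $\sigma_1,\dots,\sigma_n,g$ such that $g$ vanishes at all common zeros of the $\sigma_i$ in $(\mathbb C^*)^d$. There is an integer $M\geq 1$ such that, for every $K\ge1$,*
$$g^{MK}=\sum_i b_i\sigma_i^K,$$
*where each $b_i$ has range at most $CK$ and $\|b_i\|\le e^{CK}$.*

*Proof.* By the Nullstellensatz, $g^l=\sum a_i\sigma_i$ for some $l\geq 1$. Raise this identity to the power $nK$. Each term of the expansion contains some $\sigma_i^K$. ∎

## 3. Sparse large values force short recurrences

**Proposition 3.1.** *Fix $a_1,\dots,a_{s-1}\in\mathbb Z^d$. There is $C$ with the following property. Let $r\ge1$ and $N\ge Cr$. Let $u$ be harmonic in $Q_N$, with $|u|\le1$ outside a set $S$ of at most $r^s$ sites. Then there is a nonzero $q\in\mathbb Z[X_1,\dots,X_{s-1}]$ such that*
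$$\deg q\le Cr,\qquad\|q\|\le e^{CN},\qquad |q(T^{a_1},\dots,T^{a_{s-1}})u|\le e^{CN}\ \text{ on }Q_{N-Cr}.$$

*Proof.* **Step 1: the equation in terms of $\gamma$.** We have $T_i^2=\gamma_iT_i+1$ and $T_i^{-1}=T_i-\gamma_i$. By induction, every translation can be written as
$$T^a=\sum_{\omega\in\{0,1\}^d}T^\omega f_{a,\omega}(\gamma),\tag{3.1}$$
where $f_{a,\omega}\in\mathbb Z[\xi_1,\dots,\xi_d]$ has degree at most $|a|_1$ and norm at most $2^{|a|_1}$.

Since $(T_i+T_i^{-1})^2=\gamma_i^2+4$, the product
$$G(\xi)=\prod_{\eta\in\{\pm1\}^d}\Big(\sum_i\eta_i\sqrt{4+\xi_i^2}-2d\Big)$$
is an integer polynomial such that $G(\gamma)$ is a multiple of $\Delta$. Write $G=G_0+\dots+G_D$ in homogeneous parts, and put $\sigma_i=G_0+\dots+G_i$.

*The only common zero of $\sigma_0,\dots,\sigma_D$ in $\mathbb C^d$ is $0$.* Indeed, at a common zero $\xi$ we have $G(t\xi)\equiv0$. So for some choice of signs,
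$$\sum_i\eta_i\sqrt{4+t^2\xi_i^2}=2d$$
for all small $t$, with principal square roots. Setting $t=0$ shows that all signs are positive. Comparing Taylor coefficients gives $\sum_i\xi_i^{2j}=0$ for all $j\ge1$. By Newton's identities, $\xi=0$.

**Step 2: concentrating degrees.** Fix $i$ and write $\sigma=\sigma_i$.

*Claim. If $f\in\mathbb Z[\xi]$ and $\deg f\le\tau\le K$, there is $F\in\mathbb Z[\xi]$ such that $F\equiv\sigma^Kf \pmod G$, $\|F\|\le\|G\|^K\|f\|$, and all monomials of $F$ have degree within $D$ of $iK+\tau$.*

We perform $K$ multiplications term by term, each time by $\sigma$ or by the congruent polynomial $\sigma-G$. After $j$ multiplications, define the *level* of a monomial as its degree minus $ij$.

- If the level is less than $\tau$, multiply by $\sigma-G$. The level rises by an amount in $[1,D]$.
- Otherwise multiply by $\sigma$. The level falls by an amount in $[0,D]$.

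By induction, after $j$ steps all levels lie in $[\min(j,\tau-D),\,\tau+D]$. Each step multiplies the norm by at most $\|G\|$. This proves the claim.

**Step 3: integer-valued lifts.** Let $k$ be the least integer with $k\ge D$ and $k^s\ge2^{d+1}(2D+1)r^s$. Then $k\le Cr$. Put $A=\sum_j|a_j|_1$ and $K=(A+1)k$. For $\beta\in\{0,\dots,k-1\}^{s-1}$, put $a(\beta)=\sum_j\beta_ja_j$.

For $1\le\ell\le k$, the claim with $\tau=Ak+\ell$ gives
$$\sigma^Kf_{a(\beta),\omega}\equiv\sum_{t=-D}^DF_{\beta,\ell,\omega,t}\pmod G.\tag{3.2}$$
Here $F_{\beta,\ell,\omega,t}$ is an integer form of degree
$$j(\ell,t)=iK+Ak+\ell+t,$$
and its norm is at most $e^{Ck}$. All these degrees are bounded by some $J\le Ck$.

Let $\lambda=\operatorname{lcm}(1,\dots,J)^d$. Chebyshev's estimate gives $\lambda\le e^{CJ}$. By Legendre's formula, the exponent of a prime $p$ in $|\alpha|!/\alpha!$ is at most $d\lfloor\log_pJ\rfloor$ when $|\alpha|\le J$. So these multinomial coefficients divide $\lambda$. Define a linear map by
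$$\mathcal L(\xi^\alpha)=\lambda\frac{\alpha!}{|\alpha|!}\prod_{n=1}^d\binom{x_n}{\alpha_n},\qquad|\alpha|\le J.$$
If $F$ is an integer form of degree $j\le J$, then $\mathcal LF$ is integer-valued on $\mathbb Z^d$ and bounded by $e^{CN}\|F\|$ on $Q_N$. It has degree at most $j$, and its part of degree $j$ is $\lambda F/j!$.

**Step 4: counting.** We seek integers $c_{\beta,\ell}$, not all zero, such that every polynomial
$$p_{\omega,t}=\sum_{\beta,\ell}c_{\beta,\ell}\,\mathcal LF_{\beta,\ell,\omega,t}$$
vanishes on $S$. There are $k^s$ unknowns and at most $2^d(2D+1)|S|\le k^s/2$ equations.

Siegel's lemma [BG, §2.9] states that a homogeneous integer linear system with $n$ unknowns, at most $n/2$ equations, and coefficients bounded by $H\ge1$ has a nonzero integer solution bounded by $nH$. Hence there is a solution with $|c_{\beta,\ell}|\le e^{CN}$. For this solution,
$$|p_{\omega,t}u|\le e^{CN}\quad\text{on all of }Q_N,$$
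however large $u$ is on $S$.

Let $\ell$ be the largest index for which some $c_{\beta,\ell}$ is nonzero. Put
$$q_i=\sum_\beta c_{\beta,\ell}X^\beta\ne0,\qquad h_{\omega,t}=\sum_\beta c_{\beta,\ell}F_{\beta,\ell,\omega,t}.$$
With $j=j(\ell,t)$, the polynomial $p_{\omega,t}$ has degree at most $j$, and its part of degree $j$ is $\lambda h_{\omega,t}/j!$. By (2.2),
$$|h_{\omega,t}(\gamma)u|=\lambda^{-1}|\Delta^j(p_{\omega,t}u)|\le e^{CN}\quad\text{on }Q_{N-J}.$$
By (3.1) and (3.2),
$$\sigma_i(\gamma)^Kq_i(T^{a_1},\dots,T^{a_{s-1}})\equiv\sum_{\omega,t}T^\omega h_{\omega,t}(\gamma)\pmod\Delta .$$
Therefore
$$|\sigma_i(\gamma)^Kq_i(T^{a_1},\dots,T^{a_{s-1}})u|\le e^{CN}\quad\text{on }Q_{N-Ck}.\tag{3.3}$$

**Step 5: combining the relations.** By Step 1, at a common zero of the Laurent polynomials $\sigma_i(\gamma)$ every $T_j$ equals $\pm1$. So $g=T^{2a_1}-1$ vanishes there. Take $M$ from Lemma 2.2. That lemma and (3.3) show that
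$$q=(X_1^2-1)^{MK}\prod_{i=0}^Dq_i$$
has all the required properties. ∎

## 4. Flat exceptional sets in even dimensions

This section is needed only for even $d$. We begin with a vector-valued planar estimate.

**Lemma 4.1.** *For every $H$ there is $C$ with the following property. Let $\Lambda$ be an invertible operator on a complex normed space, with $\|\Lambda\|,\|\Lambda^{-1}\|\le H$. Let $k\geq 1$, and let $U$ map $\mathbb Z^2\cap[-4k,4k]^2$ to this space. Suppose that*
$$\|(T_1+T_1^{-1}+T_2+T_2^{-1}-\Lambda)U\|\le1$$
*at interior points, and that $\|U\|\le1$ outside a set $E$ with $|E|\le k^2/C$. Then $\|U(0)\|\le e^{Ck}$.*

*Proof.* Use the coordinates $a=x_1+x_2$ and $b=x_1-x_2$, and set $U=0$ where $a+b$ is odd. Let $X,Y$ be the unit shifts in $a,b$. The hypothesis becomes $\|PU\|\le1$ in the interior of $[-4k,4k]^2$, where
$$P=(X+X^{-1})\delta-\Lambda,\qquad\delta=Y+Y^{-1}.$$

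**Extension step.** Let $r\ge1000$ be an integer, $h=\lfloor r/100\rfloor$ and $n=\lfloor h/10\rfloor$. Consider a square of radius $2r$ in the domain that contains fewer than $nh$ points of $E$. Translate its centre to $0$.

Suppose that $\|U\|\le M$ for $|a|\le A$, $|b|\le B$, where $M\ge1$ and $A,B\in[r/2,3r/2]$ are integers. We claim that
$$\|U\|\le e^{Cr}M\quad\text{for }|a|\le A+h-2n,\quad |b|\le B-n.\tag{4.1}$$

Put $U_j=U(A+j,\cdot)$. The equation gives
$$\delta^{j+1}U_{j+1}=\Lambda\,\delta^jU_j-\delta^{j+1}U_{j-1}+O(2^j).$$
By induction, $\|\delta^jU_j(b)\|\le C^jM$ for $|b|\le B-j$ and $0\le j\le h$. Hence $\|(1+Y^2)^hU_j\|\le C^hM$ whenever this expression uses only points of $[-B,B]$.

Call a row $\{a=\text{const}\}$ of the square *heavy* if it contains at least $h$ points of $E$. There are fewer than $n$ heavy rows. If row $A+j$ is not heavy and $|b|\le B$, apply Lemma 2.1 on the interval of length $4h$ that starts at $b$ and points towards $0$. This gives $\|U_j(b)\|\le e^{Cr}M$. The same argument applies below row $-A$. So $\|U\|\le e^{Cr}M$ for $|a|\le A+h$, $|b|\le B$, except on heavy rows.

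Now fix $(a_0,b_0)$ in the rectangle of (4.1). By (2.3), there is a polynomial $p(a)$ of degree less than $n$ that equals $1$ at $a_0$, vanishes on all heavy rows other than $a_0$, and is bounded by $e^{Cn}$ for $|a-a_0|\le2n$. By (2.1),
$$\|P^n(pU)(a,b_0)\|\le e^{Cn}\quad\text{for }|a-a_0|\le n.$$
Let $V=U\mathbf 1_{\{a=a_0\}}$. Then $\|pU-V\|\le e^{Cr}M$ for $|a-a_0|\le2n$, $|b-b_0|\le n$. It follows that $\|P^nV(a,b_0)\|\le e^{Cr}M$ for $|a-a_0|\le n$. For all other $a$, $P^nV(a,b_0)=0$.

Summation against $\mathrm i^a$, where $\mathrm i=\sqrt{-1}$, annihilates $X+X^{-1}$. Thus
$$\sum_a\mathrm i^{\,a-a_0}P^nV(a,b_0)=(-\Lambda)^nU(a_0,b_0).$$
Since $\|\Lambda^{-1}\|\le H$, this proves (4.1).

Apply (4.1) with $A=B=r$, and then again with the coordinates exchanged. A bound $M$ on the square of radius $r$ yields a bound $e^{Cr}M$ on the square of radius $r+h-3n\ge1.005\,r$.

**Iteration.** Suppose that $|E|/k^2$ is small enough. By the weak-type Hardy–Littlewood maximal inequality, there is a lattice point $z\in[-k,k]^2$ such that every square of radius $\rho\ge1$ centred at $z$ contains at most $10^{-7}\rho^2$ points of $E$.

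The square of radius $1000$ about $z$ then misses $E$, which settles the case $k\le1000$. Since $nh\ge10^{-6}r^2$, the extension step applies about $z$ whenever $1000\le r<k$. Start with $r=1000$ and $M=1$, and iterate until the radius is at least $k$. The final square contains the origin. The radii grow geometrically, so the total loss is at most $e^{Ck}$. ∎

**Proposition 4.2.** *Let $d$ be even, and fix a linear subspace $L\subset\mathbb R^d$ of dimension $s$. There is an integer $C_L$ with the following property. Let $k\ge1$ be an integer, and let $u$ be harmonic in $Q_{C_Lk}$. Suppose that $|u|\le1$ outside a set $S$, that $|S|\le k^s/C_L$, and that $S$ lies within distance $k$ of $L$. Then $|u(0)|\le e^{C_Lk}$.*

*Proof.* Write $d=2m+2$, so that $s=m+2$. All operators below have range $O(k)$ and are evaluated within distance $O(k)$ of the origin. We choose $C_L$ last, large enough that all these expressions are defined.

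**Splitting the Laplacian.** Choose a linear functional $\ell$ that vanishes on $L$ and separates the distinct classes of $\{0,\pm e_1,\dots,\pm e_d\}$ modulo $L$. Let $t_1<\dots<t_n$ be its values on this set. Write $\Delta=P_1+\dots+P_n$, where $P_j$ collects the terms $T^v$ with $\ell(v)=t_j$. Put $\pi_j=P_1+\dots+P_j$.

For $j<n$, harmonicity gives
$$\pi_j^{K}u(x)=(\pi_j-\Delta)^{K}u(x).$$
The left side uses only sites $y$ with $\ell(y-x)\le Kt_j$. The right side uses only sites with $\ell(y-x)\ge Kt_{j+1}$. On $S$ we have $|\ell|\le Ck$. So if $K$ is a large fixed multiple of $k$, one of the two sides uses no site of $S$, and $|\pi_j^Ku(x)|\le(4d)^K$. Also $\pi_n^Ku=0$.

By Lemma 2.2, for any fixed $g$ that vanishes on the common zeros of the $P_j$,
$$|g^Ku|\le e^{Ck}\tag{4.2}$$
when $K$ is a sufficiently large fixed multiple of $k$. We use only finitely many $g$, and take the same $K\ge k$ for all of them.

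Let $Z=\{i:e_i\in L\}$. Partition the other indices into *blocks* by the relation $e_i\equiv\pm e_j\pmod L$. After reflecting coordinates, all these signs are positive. The $P_j$ are then
$$\sum_{i\in Z}(T_i+T_i^{-1})-2d\qquad\text{and}\qquad\sum_{i\in I}T_i,\quad\sum_{i\in I}T_i^{-1}\quad(I\text{ a block}).$$

If $Z$ is empty or some block is a singleton, the $P_j$ have no common zero. Then (4.2) with $g=1$ finishes the proof.

Otherwise, note that there are at least $m$ blocks, since their representatives span $\mathbb R^d/L$. As $d=2m+2$, there are exactly $m$ blocks, and only two cases remain.

**Case 1: $|Z|=1$, one block is a triple, and the others are pairs.** Relabel so that the pairs are $\{2i-1,2i\}$ for $i<m$, the triple is $\{d-3,d-2,d-1\}$, and $Z=\{d\}$. The equations $1+X+X'=0$ and $1+X^{-1}+X'^{-1}=0$ force $X$ and $X'$ to be primitive cube roots of unity. So (4.2) applies to $g_v(T^v)$ for the following directions and polynomials:

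- $v=e_{2i-1}-e_{2i}$ for $i<m$, with $g_v(t)=1+t$;
- $v=e_{d-3}-e_{d-1}$ and $v=e_{d-2}-e_{d-1}$, with $g_v(t)=1+t+t^2$;
- $v=e_d$, with $g_v(t)=1-2dt+t^2$.

These are $s$ independent directions, and $|S|<K^s$. Lemma 2.1 on the lattice they generate gives $|u(0)|\le e^{Ck}$.

**Case 2: $|Z|=2$ and all blocks are pairs.** Relabel so that the pairs are $\{2i-1,2i\}$ for $i\le m$. Write $x=(y,w)\in\mathbb Z^{2m}\times\mathbb Z^2$ and $D_i=T_{2i-1}+T_{2i}$. If $A_w$ is the adjacency operator in $w$, then
$$\Delta=A_w-2d+\sum_{i=1}^mD_i\,(1+T_{2i-1}^{-1}T_{2i}^{-1}).$$
By (4.2), $|D_i^Ku|\le e^{Ck}$. Hence $|D^\beta u|\le e^{Ck}$ for every multi-index with $|\beta|=mK$. Define
$$\mathcal I=\{(\beta,y):|\beta|<mK,\ |y|_\infty\le|\beta|\},\qquad U(w)=\big(D^\beta u(y,w)\big)_{(\beta,y)\in\mathcal I}\in\ell^\infty(\mathcal I).$$
On $\ell^\infty(\mathcal I)$, let
$$\mathcal NF(\beta,y)=\sum_{i=1}^m\big(F(\beta+e_i,y)+F(\beta+e_i,\,y-e_{2i-1}-e_{2i})\big)$$
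if $|\beta|<mK-1$, and let $\mathcal NF(\beta,y)=0$ otherwise. Then $\|\mathcal N\|\le2m$. So $\Lambda=2d-\mathcal N$ satisfies $\|\Lambda\|\le3d$ and $\|\Lambda^{-1}\|\le1$. Harmonicity gives
$$\|(A_w-\Lambda)U\|\le e^{Ck}.$$

Let $E$ be the set of $w\in[-4k,4k]^2$ over which $S$ has at least $K^m$ points. Then $|E|\le k^2/C_L$. For $w$ in this square but outside $E$, and for $|y|_\infty\le2mK$, apply Lemma 2.1 with all $g_i(t)=1+t$ to
$$(t_1,\dots,t_m)\mapsto u\Big(y+\sum_it_i(e_{2i-1}-e_{2i}),\,w\Big).$$
This gives $|u(y,w)|\le e^{Ck}$, and hence $\|U(w)\|\le e^{Ck}$. Lemma 4.1, applied to $e^{-Ck}U$, now gives $|u(0)|\le\|U(0)\|\le e^{Ck}$. ∎

## 5. The exponential estimate

**Proposition 5.1.** *There are $\varepsilon\in(0,1]$ and $K\geq 1$, depending only on $d$, with the following property. If $u$ is harmonic in $Q_N$ and $|u|>1$ at no more than $\varepsilon N^s$ sites, then $|u(0)|\le e^{KN}$.*

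We use three classical facts. Here $\mathcal H^s$ denotes Hausdorff measure.

**(A) Density theorem** [AFP, Theorem 2.56]. If $\nu$ is a finite Borel measure on $\mathbb R^d$ and $\Gamma$ is a Borel set, then $\nu(B(\xi,\rho)\setminus\Gamma)=o(\rho^s)$ as $\rho\to0$, for $\mathcal H^s$-almost every $\xi\in\Gamma$.

**(B) Besicovitch–Federer theorem** [Ma, Theorems 15.21 and 18.1]. Let $A$ be a Borel set with $\mathcal H^s(A)<\infty$. Suppose that $\mathcal H^s(A\cap\Gamma)=0$ for every $s$-dimensional $C^1$ submanifold $\Gamma$. Then the orthogonal projection of $A$ onto almost every $s$-plane is Lebesgue-null.

**(C) Mahler measure** [BG, §1.6]. The quantity $\mathsf M(f)=\exp\int_{\mathbb T^n}\log|f|$ is multiplicative, and is at least $1$ for nonzero integer polynomials. If $f$ has partial degrees $d_1,\dots,d_n$, then $\mathsf M(f)\le\|f\|\le2^{d_1+\dots+d_n}\mathsf M(f)$. Consequently, for every nonzero integer polynomial $q$,
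$$\|f\|\le2^{d_1+\dots+d_n}\|qf\|.\tag{5.1}$$

*Proof of Proposition 5.1.* **Step 1: minimal counterexamples.** Suppose the statement fails with $(\varepsilon,K)=(1/n,n)$ for every $n$. Let $N=N_n$ be the *smallest* radius at which it fails, and let $u_n$ be a counterexample. With $E_n=\{|u_n|>1\}$, we have
$$|E_n|\le N^s/n,\qquad|u_n(0)|>e^{nN}.$$
Since $0\in E_n$, we have $N\to\infty$. Put
$$v_n=e^{-nN/2}u_n,\qquad S_n=\{x\in Q_{N/2}:|v_n(x)|>1\}\subset E_n.$$
Let $x\in S_n$, and let $r$ be an integer with $1\le r\le N/2$. Then $|u_n(x)|>e^{nr}$. By the minimality of $N$,
$$|E_n\cap Q_r(x)|>r^s/n.\tag{5.2}$$

The measures $\nu_n=nN^{-s}\sum_{x\in E_n}\delta_{x/N}$ have mass at most $1$. Pass to a subsequence along which $\nu_n\to\nu$ weakly and $S_n/N$ converges to a compact set $\Sigma$ in the Hausdorff metric. By (5.2), for some $c_0>0$,
$$\nu(B(\xi,\rho))\ge c_0\rho^s\qquad(\xi\in\Sigma,\ 0<\rho\le1/2).\tag{5.3}$$
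So a $\rho$-separated subset of $\Sigma$ has $O(\rho^{-s})$ points. Hence $\mathcal H^s(\Sigma)<\infty$.

Let $\Omega=(-1/2,1/2)^d$. Call $\xi\in\Omega$ *tame* if there are a neighbourhood $W$ of $\xi$ and a constant $C$ such that, for all large $n$,
$$|v_n(x)|\le e^{CN}\quad\text{whenever }x/N\in W.$$
Let $\Sigma^*$ be the set of points of $\Omega$ that are not tame. It is relatively closed in $\Omega$ and contained in $\Sigma$. It contains $0$, because $|v_n(0)|>e^{nN/2}$. We will reach a contradiction by showing that $0$ is tame.

**Step 2: filling cells.** *Let $F\subset\Omega$ be a closed parallelepiped of dimension at least $s-1$, with edges parallel to integer vectors. If its relative boundary $\partial F$ is tame, then $F$ is tame.*

By slicing, we may assume that $F$ has dimension $s-1$, with edge directions $a_1,\dots,a_{s-1}\in\mathbb Z^d$. By compactness, there is $\eta>0$ with two properties. The closed $2\eta$-neighbourhood of $F$ lies in $\Omega$. For large $n$, $|v_n(x)|\le e^{CN}$ whenever $x/N$ is within $2\eta$ of $\partial F$.

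Apply Proposition 3.1 to $v_n$ on $Q_{\lfloor N/2\rfloor}$, with $r=\lceil Nn^{-1/s}\rceil=o(N)$. We obtain a nonzero integer polynomial $q_n$ of degree $o(N)$ such that
$$\|q_n\|\le e^{CN},\qquad |q_n(T^{a_1},\dots,T^{a_{s-1}})v_n|\le e^{CN}\ \text{ on }Q_{N/2-o(N)}.$$

Let $x$ be a site with $x/N\in F'=F+\zeta$, where $|\zeta|<\eta$. For $t\in\mathbb Z^{s-1}$, put $f(t)=v_n(x+\sum t_ia_i)$ if this site lies in $NF'$, and put $f(t)=0$ otherwise. Consider the sites used in computing $q_n(T)f(t)$.

- If all lie in $NF'$, the recurrence bounds the value by $e^{CN}$.
- If none lies in $NF'$, the value is zero.
- Otherwise all are within $o(N)$ of $N\partial F'$, and the value is at most $e^{CN}$ by the choice of $\eta$.

Both $f$ and $q_n(T)f$ are supported in a box of side $O(N)$. Applying (5.1) to a monomial multiple of $\sum_tf(t)X^{-t}$ gives
$$|v_n(x)|=|f(0)|\le e^{CN},$$
uniformly in $x$. So $F$ is tame.

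**Step 3: unrectifiability.** *If $d$ is even, then $\mathcal H^s(\Sigma^*\cap\Gamma)=0$ for every $s$-dimensional $C^1$ submanifold $\Gamma$.*

By (A), it suffices to show that a point $\xi\in\Gamma\cap\Omega$ is tame if $\nu(B(\xi,\rho)\setminus\Gamma)=o(\rho^s)$. Let $L$ be the tangent space of $\Gamma$ at such a point.

The set $\Sigma\cap B(\xi,\rho)$ lies within distance $o(\rho)$ of $\xi+L$. If not, then for some $\eta\in(0,1)$ and arbitrarily small $\rho$, it contains a point $\zeta$ at distance at least $\eta\rho$ from $\xi+L$. For small $\rho$, the ball $B(\zeta,\eta\rho/2)$ lies in $B(\xi,2\rho)\setminus\Gamma$. By (5.3), this contradicts the choice of $\xi$.

Take $C_L$ from Proposition 4.2. Choose $\theta>0$ so small that $B(\xi,2\sqrt d\,C_L\theta)\subset\Omega$, and that the part of $\Sigma$ in this ball lies within $\theta/4$ of $\xi+L$. Put $k=\lfloor\theta N\rfloor$.

For large $n$ and every site $x$ with $|x/N-\xi|<\theta/4$, the set $S_n\cap Q_{C_Lk}(x)$ lies within distance $k$ of $x+L$. It has at most $N^s/n\le k^s/C_L$ points. Proposition 4.2 gives $|v_n(x)|\le e^{C_Lk}$, so $\xi$ is tame.

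**Step 4: a tame skeleton.** There are orthonormal coordinates in which the projection of $\Sigma^*$ onto every set of $d-s+2$ coordinates is Lebesgue-null.

- If $d$ is odd, then $d-s+2=s+1$. Any coordinates work, since $\mathcal H^s(\Sigma^*)<\infty$.
- If $d$ is even, then $d-s+2=s$. Almost every orthonormal frame works, by Step 3 and (B).

An $(s-2)$-dimensional face of a box $\prod_i[-t_i,t_i]$ is obtained by fixing $d-s+2$ coordinates at values $\pm t_i$. So for almost every small $t\in(0,\infty)^d$, the box lies in $\Omega$ and all these faces miss $\Sigma^*$.

The union of these faces is compact. We can therefore perturb the box to a parallelepiped $\Pi\subset\Omega$, centred at $0$ and with rational edges, whose $(s-2)$-dimensional faces are still tame.

By Step 2, the faces of $\Pi$ of dimensions $s-1,s,\dots,d$ are successively tame. In particular $0$ is tame, which is the desired contradiction. ∎

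## 6. Removing the exponential loss

Write $\partial_i=T_i-1$. We use the standard gradient estimate [La, Theorem 1.7.1]: if $u$ is harmonic in $Q_\rho(x)$, then
$$|\partial_iu(x)|\le\frac C\rho\max_{Q_\rho(x)}|u|.\tag{6.1}$$
Let $u$ be harmonic in $Q_R$ and let $1\le j\le R/4$. Applying (6.1) $j$ times with $\rho=\lfloor R/(2j)\rfloor$ gives
$$\max_{Q_{R/2}}|\partial_i^ju|\le(C_0j/R)^j\max_{Q_R}|u|,\tag{6.2}$$
where $C_0=C_0(d)\ge1$. Put $\kappa=1/(2e^2C_0)$.

**Lemma 6.1.** *Let $k,b\in[1,\kappa R]$ be integers. Let $u$ be harmonic in $Q_R$, with $|u|\le e^k$ everywhere and $|u|>1$ at fewer than $b^d$ sites. Then*
$$\log|u(0)|\le C(1+bk/R)\log R.$$

*Proof.* **One line.** Let $f(t)$, $|t|\le R/4$, be the restriction of $u$ to a coordinate line in $Q_{R/4}$. Suppose that $|f|>A$ at fewer than $b$ points, where $A\ge1$.

Put $h=\lfloor\kappa R/k\rfloor\ge\kappa R/(2k)$. Call a positive integer $t$ *good* if neither $t$ nor $-t$ is exceptional. For $1\le j\le k$, let $t_j$ be the $(jh)$-th good integer. Then
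$$jh\le t_j\le jh+b\le2\kappa R\le R/4,\qquad|t_i-t_j|\ge|i-j|h.$$

Interpolate $f$ at the $2k$ nodes $\pm t_j$ and evaluate at $0$. Since
$$\prod_{i\ne j}\frac{i^2}{|i^2-j^2|}=\frac{2\,k!^2}{(k-j)!\,(k+j)!}\le2,$$
the Lagrange weight of $\pm t_j$ has modulus
$$\frac12\prod_{i\ne j}\frac{t_i^2}{|t_i^2-t_j^2|}\le\prod_{i=1}^k\Big(1+\frac b{ih}\Big)^2\le\exp\Big(\frac{2b}h(1+\log k)\Big).$$

The interpolation error has modulus $|f[0,\pm t_1,\dots,\pm t_k]|\prod_jt_j^2$. This divided difference is a convex combination of values of $\partial^{2k}f/(2k)!$ within the span of the nodes. To see this, choose a missing integer between the extreme nodes. The divided difference is a convex combination of the two obtained by replacing one extreme node with that integer. Repeat until the nodes are consecutive.

By (6.2), the error is therefore at most
$$e^k\,\frac{(2C_0k/R)^{2k}(2\kappa R)^{2k}}{(2k)!}\le e^k(2eC_0\kappa)^{2k}\le1.$$
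Hence $|f(0)|\le WA$, where
$$W=1+2k\exp\Big(\frac{2b}h(1+\log k)\Big),\qquad \log W\le C(1+bk/R)\log R.$$

**Induction on dimension.** Consider a section of $Q_{R/4}$ obtained by fixing the last $d-n$ coordinates. We claim that if it contains fewer than $b^n$ sites with $|u|>1$, then $|u|\le W^n$ at its centre.

This is clear for $n=0$. For $n\ge1$, fewer than $b$ of its $(n-1)$-dimensional sections contain $b^{n-1}$ or more such sites. Apply the one-line estimate, with $A=W^{n-1}$, to the line through the centres of these sections. The case $n=d$ proves the lemma. ∎

**Proof of Theorem 1.** It suffices to prove the upper bounds under the assumption $|u|\le1$ outside $S$. The general case follows by scaling, including the case where $u$ vanishes outside $S$. We may assume that $S\ne\varnothing$. Then $N\ge c^{-1/s}$, so taking $c$ small makes $N$ as large as we need.

*An exponential bound.* Put
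$$r=\lceil(|S|/\varepsilon)^{1/s}\rceil\le2(c/\varepsilon)^{1/s}N,\qquad R=\Big\lfloor\frac{N}{10(d+1)}\Big\rfloor .$$
For small $c$, Proposition 5.1 on the cubes $Q_r(x)$ gives $|u|\le e^{k_0}$ on $Q_{0.9N}$, where $k_0=\lceil Kr\rceil\le\kappa R$.

*A polynomial bound.* Put $b=\lfloor|S|^{1/d}\rfloor+1$. Since $d\ge3$, we have $s\le d-1$. Therefore
$$b\le2|S|^{1/d}\le2N^{1-1/d}.$$
Lemma 6.1 turns a bound $e^{k_j}$ on a cube into a bound $e^{k_{j+1}}$ on the concentric cube whose radius is smaller by $R$, with
$$k_{j+1}\le C(1+N^{-1/d}k_j)\log N.$$
Thus $k_j\le CN^{1-j/d}(\log N)^j$ for $1\le j\le d$, and $k_{d+1}\le C\log N$. For large $N$, all these numbers and $b$ are at most $\kappa R$, so each application is legitimate. We conclude that $|u|\le N^{C_1}$ on $Q_{0.8N}$, with $C_1=C_1(d)$.

*The final bound.* Put $M(t)=\max_{Q_t}|u|$, $J=\lceil dC_1\rceil+2$ and $\theta=0.3/J$. Every cube $Q_b(x)\subset Q_N$ contains a site outside $S$. Summing (6.1) along a path from $x$ to that site gives
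$$M(t)\le1+\alpha\,M(t+\theta N)\qquad(t+\theta N\le0.8N),$$
where $\alpha=Cb/N=O(N^{-1/d})$. For large $N$, we have $\alpha\le1/3$ and $\alpha^{J-1}N^{C_1}\le1$. Iterating $J$ times yields
$$M(N/2)\le\frac1{1-\alpha}+\alpha^JN^{C_1}\le1+3\alpha .$$
This is at most $2$, and also at most $1+C|S|^{1/d}/N$. ∎
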